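\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathsf{E}}
\newcommand{\x}{{\bf x}}
\newcommand{\kk}{{\bf k}}

\title{ABSENCE OF UNBINDING FOR SELF-AVOIDING POLYMERS ON A FLUCTUATING SURFACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that long self-avoiding lattice chains do not unbind from a
penetrable attractive surface at any finite temperature. In three
dimensions, for an interface or a membrane of any stiffness and any bounded
number of monomers per unit area, a finite fraction of the monomers lies on
the surface. The unbinding transition of variational mean-field theory is
therefore absent in this model. For a rigid plane the proof applies in every
dimension $d\ge2$. It establishes the conjecture that the adsorption
threshold is zero, which was open for $d=3$ and $4$. On a membrane, the
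chains keep a component of the slope bounded over a finite fraction of the
area. This fraction vanishes for the bare membrane.
\end{abstract}

\noindent PACS: 61.41, 68.10, 05.50
\bigskip

Liquid interfaces and membranes that carry polymers differ from solid walls
in two ways: they fluctuate, and the chains may be able to cross them. Garel,
Kardar and Orland \cite{GKO} included both features in a variational
mean-field theory. They found that chains with excluded volume $v$, at $c$
monomers per unit area, bind to the surface and stiffen it below
$T_c=2\sqrt2/(cv)$, and leave it above $T_c$. Adsorption on flexible surfaces
has also been studied by curvature expansions \cite{BMC} and by simulation
\cite{KJB}. For one chain and a {\em rigid} penetrable plane, scaling theory
\cite{BM} predicts adsorption at all temperatures. Even this case, which goes
back to Hammersley, Torrie and Whittington \cite{HTW}, has lacked a proof in
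three dimensions. Madras \cite{Madras} reduced it to showing that enough
$N$-step walks have span below $N/\ln^2N$. His condition is met for $d\ge5$
by the lace expansion \cite{HS}, and for $d=2$ by a bound in a recent preprint
\cite{Lu}. For $d=3$ and $4$, the best known bound on the span is
$N/\exp({\rm const}\cdot\log^*N)$, with $\log^*$ the iterated logarithm
\cite{APPP}. This is far from sufficient.

In this letter we prove, with no mean-field or scaling assumption, that
self-avoiding chains are adsorbed at every temperature. We first show that
confinement to a tube of width $R$ costs an entropy $o(1/R)$ per monomer,
along a sequence of widths. Since the attraction gains a free energy of order
$1/R$, this settles the rigid problem for all $d\ge2$. We then treat
fluctuating interfaces and membranes in $d=3$, for a single chain or for a
finite surface concentration of mutually avoiding chains. Finally, we show
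that the chains partially flatten a membrane, however weak the attraction.

We use the lattice version of the model of Ref.~\cite{GKO}. The surface has
real heights $z(\x)$ over a periodic $L\times L$ square lattice, with
$\sum_\x z(\x)=0$. The bare average $\langle\cdot\rangle_0$ is taken with the
Gaussian weight
\begin{equation}
\exp\Big[-\frac K2\sum_\x z(\x)\,(-\nabla^2)^n z(\x)\Big],
\end{equation}
where $\nabla^2$ is the lattice Laplacian, $n=1$ describes an interface and
$n=2$ a membrane. There are ${\cal N}$ labelled chains of $N$ monomers each.
They are nearest-neighbour walks on the sites $(\x,h)$, with integer
$|h|\le L$, and no site is occupied twice. We write $N_m={\cal N}N$ and
$c=N_m/L^2$. A monomer at $(\x,h)$ is a {\em contact} if $h$ is the integer
nearest to $z(\x)$. With ${\cal C}$ the number of contacts and $\beta=1/T$,
\begin{equation}
Z(\beta)=\Big\langle\sum_{\rm chains}e^{\beta{\cal C}}\Big\rangle_0 .
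\end{equation}
The thermodynamic limit is taken along any sequence with
\begin{equation}\label{limit}
L\to\infty,\qquad N\le L,\qquad N/\ln L\to\infty,\qquad 0<c\le c_0 .
\end{equation}
The third condition makes the translational entropy of the chains negligible,
as in Ref.~\cite{GKO}. Both ${\cal N}=1$ and a finite concentration are
allowed. Our main result is that {\em for $n=1,2$ and all $\beta,K,c_0>0$
there is an $f>0$ such that, for $L$ large enough,}
\begin{equation}\label{main}
\ln\frac{Z(\beta)}{Z(0)}\ \ge\ fN_m .
\end{equation}

We begin with one self-avoiding walk $\omega$ on $\mathbb Z^d$, $d\ge2$,
started at the origin. Let $|\omega|$ be its number of steps, and $\Delta$ the
largest of its extents along the $d$ axes. Let $W_m$ be the number of
$m$-step walks and $\mu=\lim W_m^{1/m}$. The {\em weight} of $\omega$ is
$\mu^{-|\omega|}$. A walk of $m\ge1$ steps is a {\em bridge} if its first
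coordinate obeys $0<x_1(j)\le x_1(m)$ for $1\le j\le m$, and $x_1(m)$ is then
its span. A bridge is {\em irreducible} if it is not a concatenation of two
bridges. Every bridge splits into irreducible ones in exactly one way. We use
three published results. Throughout, $C$ denotes constants whose value may
change from line to line.
\par\noindent
{\bf (a)} $W_m\le\mu^me^{C\sqrt m}$ (Hammersley and Welsh \cite{HW}).
\par\noindent
{\bf (b)} The weights of the irreducible bridges sum to one (Kesten
\cite{Kesten}). They thus define a probability distribution. We write
$\E[X;{\cal A}]$ for the mean of $X$ times the indicator of ${\cal A}$ in this
distribution.
\par\noindent
{\bf (c)} $\E|\omega|=\infty$, and for any fixed $\epsilon>0$ the fraction of
$m$-step walks that reach distance $\epsilon m$ decays exponentially in $m$
(Duminil-Copin and Hammond \cite{DCH}).

Every walk reaches distance at least $\Delta/2$. By (a) and (c), for each
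$\lambda\ge1$ there is therefore an $\epsilon_\lambda>0$ such that, for large
$m$,
\begin{equation}\label{subbal}
\#\{\omega:\ |\omega|=m,\ \Delta\ge m/\lambda\}\le\mu^me^{-\epsilon_\lambda m}.
\end{equation}
For integer $r\ge1$, define
\begin{equation}
q(r)=\E[1;\Delta>r],\qquad g(r)=\E[\Delta;\Delta\le r].
\end{equation}
By (b), $q(r)\to0$. Also $q(r)>0$, since one step along $x_1$ followed by any
number of steps along $x_2$ is an irreducible bridge. Moreover,
\begin{equation}\label{ratio}
\E[\,|\omega|;\Delta\le r]\,/\,g(r)\to\infty\qquad(r\to\infty).
\end{equation}
If $g$ is bounded, this follows from $\E|\omega|=\infty$. If $g$ is unbounded,
note that $C_\lambda=\E[\Delta;|\omega|\le\lambda\Delta]$ is finite by
eq.~(\ref{subbal}). The numerator is at least $\lambda(g(r)-C_\lambda)$, and
$\lambda$ is arbitrary.

Let $W_m(R)$ count the $m$-step bridges whose $d-1$ transverse coordinates
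stay in $[-R,R]$. The entropy lost per monomer in this tube,
\begin{equation}
\delta_R=\ln\mu-\liminf_{m\to\infty}\frac1m\ln W_m(R),
\end{equation}
is non-negative and non-increasing in $R$. Scaling predicts
$\delta_R\sim R^{-1/\nu}$, with $\nu$ the swelling exponent \cite{DdG}. We
shall prove that, {\em for every $d\ge2$,}
\begin{equation}\label{tube}
\liminf_{R\to\infty}R\,\delta_R=0 .
\end{equation}
The proof combines two estimates. The first shows that if confinement costs
at least ${\rm const}/R$, then $q(r)$ decays more slowly than any power. The
second shows that such a slow decay forces large walks to be strongly coiled,
which makes confinement cheap after all.

The first estimate is variational. Let $t>0$ and $R=(2d+1)r$. We claim that
\begin{equation}\label{var}
\delta_R>t\quad\Longrightarrow\quad
\E[\,e^{t|\omega|}-1;\Delta\le r]\le2q(r)+\frac{g(r)}r .
\end{equation}
Denote by ${\bf y}(\omega)$ the transverse displacement between the ends of
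$\omega$. For ${\bf y},{\bf y}'$ in the cube $Q=\{1,\dots,2dr\}^{d-1}$,
introduce the transfer matrix
\begin{equation}
{\cal T}({\bf y},{\bf y}')=
\E[\,e^{t|\omega|};\ \Delta\le r,\ {\bf y}(\omega)={\bf y}'-{\bf y}].
\end{equation}
Its entries are finite, because $\Delta\le r$ implies $|\omega|\le(r+1)^d$.
It is symmetric by transverse reflection. Let $\Lambda$ be its largest
eigenvalue, so that ${\rm tr}\,{\cal T}^{2j}\ge\Lambda^{2j}$. Each diagonal
entry of ${\cal T}^{2j}$ is a sum of $(e^t/\mu)^{|\omega|}$ over distinct
bridges. These bridges lie in the tube of half-width $R$, have
${\bf y}(\omega)=0$, and have at most $2j(r+1)^d$ steps.

Suppose that $\Lambda>1$, and choose $j$ with $\Lambda^{2j}>2j(r+1)^d|Q|$.
Then for some length $m$ there are at least $(\mu e^{-t})^m$ such bridges.
They can be concatenated freely without leaving the tube, and any total length
is reached by adding fewer than $m$ straight steps. This gives
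$\delta_R\le t$. Hence $\delta_R>t$ implies $\Lambda\le1$, and the Rayleigh
quotient of the constant vector yields
\begin{align}
1&\ge\E\Big[e^{t|\omega|}\prod_{a=1}^{d-1}
\Big(1-\frac{|y_a(\omega)|}{2dr}\Big);\Delta\le r\Big]
\ge\E\Big[e^{t|\omega|}\Big(1-\frac\Delta{2r}\Big);\Delta\le r\Big]
\nonumber\\
&\ge1-q(r)-\frac{g(r)}{2r}+\frac12\,\E[\,e^{t|\omega|}-1;\Delta\le r],
\end{align}
which proves eq.~(\ref{var}).

The second estimate states that, for all large $r$,
\begin{equation}\label{coil}
\sum_{\substack{\omega:\ r/2<\Delta\le r\\ |\omega|\le M(r)\,r}}
\mu^{-|\omega|}\le\frac1r\,,
\qquad
M(r)=\frac{\ln r}{32\ln\left(2\mu/q(r)^2\right)} ,
\end{equation}
where the sum is over all self-avoiding walks with the stated properties. We
prove it by cutting the walk into bridges and arches. Krachun and Panagiotis
\cite{KP} used bounds on these two kinds of pieces to control the speed of
walks on the hexagonal lattice, where the bounds come from integrability.
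Here both are controlled by the unknown function $q$.

Write $q=q(r)$ and $M=M(r)$, and note that $M\le\ln r$. Let $B_j$ be the total
weight of bridges of span $j$ with $\Delta\le r$. Their irreducible pieces
also have $\Delta\le r$, so
\begin{equation}
\sum_{j\ge1}B_j\le\sum_{l\ge1}(1-q)^l\le1/q .
\end{equation}
We can therefore fix an integer $\sigma\in[r^{1/4},3r^{1/4}]$ with
$r^{1/4}B_\sigma\le1/q$. An {\em arch} is a walk with $\Delta\le r$ whose
first step leads to $x_1=1$, which then stays in $1\le x_1\le\sigma$, and which
ends at $x_1=1$. Cut an arch at its last visit to its highest level $x_1=j$,
as in Ref.~\cite{HW}. The first part is a bridge of span $j$. So is the second
part, once it is reversed and given an extra initial step. Both bridges have
$\Delta\le r$, and together they determine the arch. The total weight $A$ of
the arches thus satisfies
\begin{equation}\label{arch}
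A\le\mu\sum_jB_j^2\le\mu/q^2,\qquad A+r^{1/4}B_\sigma\le2\mu/q^2 .
\end{equation}

Now take a walk counted in eq.~(\ref{coil}). At the price of a factor $d$, we
may assume that its extent along $x_1$ exceeds $r/2$. Each step along this
axis crosses exactly one of the $\sigma$ families of planes
$x_1\in s+\frac12+\sigma\mathbb Z$, $0\le s<\sigma$. Some family is therefore
crossed by only $J\le Mr/\sigma$ steps. Cut the walk just before each of
these steps, which gives two end pieces and $J-1$ interior pieces. Up to
reflection, an interior piece is an arch if the next crossing is on the same
plane, and a bridge of span $\sigma$ otherwise. The orientation of the first
interior piece and the sequence of types fix all the other orientations.

The walk traverses at least $r/(2\sigma)-2\ge r/(4\sigma)$ of the slabs
between consecutive planes, so at least $r/(4\sigma)$ interior pieces are
bridges. We drop the avoidance between pieces and insert a factor $r^{1/4}$
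for each bridge. By eq.~(\ref{arch}), the total weight of the interior pieces
is then at most
\begin{equation}
r^{-r/(16\sigma)}\big(A+r^{1/4}B_\sigma\big)^{J-1}
\le r^{-r/(16\sigma)}\big(2\mu/q^2\big)^{Mr/\sigma}
=r^{-r/(32\sigma)} .
\end{equation}
By (a), each end piece contributes at most $(Mr+1)e^{C\sqrt{Mr}}$. There are
at most $2dMr$ choices for the axis, $s$, $J$ and the first orientation. The
sum in eq.~(\ref{coil}) is thus bounded by
\begin{equation}
2dMr\,(Mr+1)^2\exp\Big(2C\sqrt{r\ln r}-\frac{r^{3/4}\ln r}{96}\Big),
\end{equation}
which is less than $1/r$ for large $r$.

We can now prove eq.~(\ref{tube}). If it is false, there is a $b>0$ with
$\delta_{(2d+1)r}>b/r$ for all large $r$. Then eq.~(\ref{var}) gives
\begin{equation}\label{hyp}
\E[\,e^{b|\omega|/r}-1;\Delta\le r]\le2q(r)+g(r)/r .
\end{equation}
Using $e^x-1\ge x$ and eq.~(\ref{ratio}), we find $g(r)=o(rq(r))$. Set
\begin{equation}
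q_i=q(2^i),\qquad p_i=q_{i-1}-q_i,\qquad u_i=-\ln q_i ,
\end{equation}
so that $u_i\to\infty$. Since $2^{i-1}p_i\le g(2^i)$,
\begin{equation}\label{slow}
0\le u_i-u_{i-1}\le p_i/q_i\to0,\qquad\text{and hence}\qquad u_i/i\to0 .
\end{equation}

We next use eq.~(\ref{hyp}) again at $r=2^i$, this time with
$e^x-1\ge x^2/2$. By eq.~(\ref{coil}), the irreducible bridges with
$r/2<\Delta\le r$ and $|\omega|>M(r)r$ have probability at least
$p_i-2^{-i}$. For large $i$ we obtain
\begin{equation}
\tfrac12b^2M(2^i)^2\,(p_i-2^{-i})\le3q_i,\qquad
M(2^i)\ge\frac i{100\,u_i} .
\end{equation}
It follows that
\begin{equation}
u_i-u_{i-1}\le\frac{p_i}{q_i}
\le\frac{6\cdot10^4}{b^2}\,\frac{u_i^2}{i^2}+2^{-i}e^{u_i}
\le C\,\frac{u_iu_{i-1}}{i^2} .
\end{equation}
The last step uses eq.~(\ref{slow}), by which $u_i/u_{i-1}\to1$ and
$2^{-i}e^{u_i}$ decays exponentially. Thus $1/u_{i-1}-1/u_i\le C/i^2$. Summing
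from $i+1$ to infinity and using $u_i\to\infty$ gives $1/u_i\le C/i$. This
contradicts $u_i/i\to0$, and eq.~(\ref{tube}) is proved.

Adsorption on the rigid plane $x_d=0$ follows by a pigeonhole argument of the
kind used in Ref.~\cite{Madras}. Given $\beta>0$, choose $R\ge1$ with
$R\delta_R<\beta/3$. A bridge counted by $W_m(R)$ has at least $m/(2R+1)$
sites in some layer $x_d=h_0$, with $|h_0|\le R$. Translate it vertically so
that this layer lies on the plane. Join the origin to its starting point by
$|h_0|$ vertical steps, and append $R-|h_0|$ steps along $x_1$. The result is
a self-avoiding walk of $m+R$ steps from which the bridge can be recovered.
With ${\cal C}(\omega)$ the number of sites on the plane, we conclude that
{\em for all $d\ge2$ and $\beta>0$,}
\begin{equation}\label{rigid}
\liminf_{m\to\infty}\frac1m\ln\sum_{|\omega|=m}e^{\beta{\cal C}(\omega)}
\ \ge\ \ln\mu-\delta_R+\frac\beta{2R+1}\ >\ \ln\mu .
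\end{equation}
The adsorption threshold of a penetrable plane is therefore $\beta_c=0$.

We now turn to the fluctuating surface in $d=3$. Keeping a membrane within a
distance $R$ of a plane costs a free energy of order one per area $R^2$
\cite{Helfrich}. For a stretched chain this would be of order $1/R$ per
monomer, and could outweigh a weak attraction. Eq.~(\ref{subbal}) will let us
use coiled chains instead. From here on, constants may depend on $K$. For a
linear combination $X=\sum_\x a(\x)z(\x)$,
\begin{equation}\label{gauss}
\langle X^2\rangle_0=\frac1{KL^2}\sum_{\kk\ne0}
\frac{|\hat a(\kk)|^2}{(4-2\cos k_1-2\cos k_2)^n},
\end{equation}
where $\hat a(\kk)=\sum_\x a(\x)e^{i\kk\cdot\x}$. The bracket in the
denominator lies between $4\kk^2/\pi^2$ and $\min(\kk^2,8)$. In particular,
$\langle z(\x)^2\rangle_0\le CL^2$. Suppose that $a$ annihilates affine
functions, is supported in a square of side $4R$, and has $\sum|a|\le4$.
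Taylor expansion gives $|\hat a(\kk)|\le C\min(1,R^2\kk^2)$, so that for both
$n=1$ and $n=2$,
\begin{equation}\label{curv}
\langle X^2\rangle_0\le\frac C{L^2}\sum_{\kk\ne0}\min(R^4,|\kk|^{-4})\le CR^2 .
\end{equation}

We bound $Z(\beta)$ from below by keeping a set $\Omega$ of chain
configurations. It depends on $\lambda\ge1$ and on positive integers $\rho$,
$R$, $R'$ with $\delta_R<\epsilon_\lambda$, all chosen below independently of
$L$. The base contains
\begin{equation}
\Big\lfloor\frac LN\Big\rfloor\Big\lfloor\frac L{2R+1}\Big\rfloor
\ge\frac{L^2}{12NR}\ge\frac{\cal N}{12Rc_0}
\end{equation}
disjoint strips of $N\times(2R+1)$ sites. We can thus give separate strips to
${\cal N}_a\ge\theta{\cal N}$ of the chains, where
$\theta=\min(1,1/(12Rc_0))$. Each of these chains is a bridge with
$\Delta\le N/\lambda$, in a tube of half-width $R$ over its strip. The height
of the tube axis is any integer in $[-(\rho+1)R,(\rho+1)R]$. Since
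$\delta_R<\epsilon_\lambda$, eq.~(\ref{subbal}) shows that the restriction on
$\Delta$ removes a vanishing fraction of the $W_{N-1}(R)$ bridges.

Each remaining chain is a bridge in a fixed box of its own, of size
$N\times(2R'+1)\times(2R'+1)$, in the region $L/2\le h\le L$. For large $L$
there is enough room, since the number of such boxes is of order $L^3/N$ while
${\cal N}\le c_0L^2/N$. All configurations in $\Omega$ are then self-avoiding
and mutually avoiding. On the other hand,
$Z(0)\le[L^2(2L+1)W_{N-1}]^{\cal N}$. By (a) and eq.~(\ref{limit}),
\begin{equation}\label{entropy}
\ln\frac{|\Omega|}{Z(0)}\ge-{\cal N}_aN\delta_R-N_m\delta_{R'}-o(N_m).
\end{equation}

To hold the surface near the ${\cal N}_a$ chains, cover the first $N/\lambda$
units of length of each occupied strip by a row of
$\lceil N/(2\lambda R)\rceil$ squares of side $2R$. The corners ${\bf p}$ of
these squares form two lines of equally spaced points per strip. Set
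$V=\sum_{\bf p}z({\bf p})^2/(2R^2)$, counting a point once for each line to
which it belongs. Let $\langle\cdot\rangle_1$ be the average in which the
chains are uniform on $\Omega$ and the surface, independently, has the bare
weight multiplied by $e^{-V}$. Since $V\ge0$, Jensen's inequality gives
\begin{equation}\label{jensen}
Z(\beta)\ge|\Omega|\,\langle e^{-V}\rangle_0\,
\langle e^{\beta{\cal C}}\rangle_1
\ge|\Omega|\,\langle e^{-V}\rangle_0\,e^{\beta\langle{\cal C}\rangle_1}.
\end{equation}

By Gaussian integration, $\langle e^{-V}\rangle_0^{-2}$ is the determinant of
the covariance matrix of the variables $Y_{\bf p}=z({\bf p})/R+\xi_{\bf p}$,
where the $\xi_{\bf p}$ are independent standard Gaussians. This determinant
is the product of the variances of the $Y_{\bf p}$, each conditioned on its
predecessors. We order the points along each line. For the first two points
of a line, the conditional variance is at most $1+CL^2$. For a later point
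${\bf p}$, preceded by ${\bf p}'$ and ${\bf p}''$, it is at most the variance
of $Y_{\bf p}-2Y_{{\bf p}'}+Y_{{\bf p}''}$. By eq.~(\ref{curv}) this is at most
$6+C$. There are at most $N/(\lambda R)$ later points per strip, and
$\ln L=o(N)$. Hence
\begin{equation}\label{cost}
-\ln\langle e^{-V}\rangle_0\le C_1\frac{{\cal N}_aN}{\lambda R}+o(N_m),
\end{equation}
where $C_1$ depends only on $K$.

It remains to count the contacts. Multiplying a centred Gaussian weight by
$e^{-V}$ cannot increase the variance of any linear combination of heights,
and it ensures that $\langle z({\bf p})^2\rangle_1\le R^2$. For $\x$ in one of
the squares, $z(\x)$ is the bilinear interpolation of the four corner heights
plus a remainder to which eq.~(\ref{curv}) applies. Therefore
$\langle z(\x)^2\rangle_1\le CR^2$. By Chebyshev's inequality we can fix
$\rho$, depending only on $K$, so that $|z(\x)|\le\rho R$ with probability at
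least $1/2$. When this holds, a given monomer over $\x$ is a contact for
exactly one of the $2(\rho+1)R+1$ heights of its tube. Thus
\begin{equation}\label{contacts}
\langle{\cal C}\rangle_1\ge\alpha\,\frac{{\cal N}_aN}R,\qquad
\alpha=\frac1{4\rho+6} .
\end{equation}
Collecting eqs.~(\ref{entropy})--(\ref{contacts}), we arrive at
\begin{equation}
\ln\frac{Z(\beta)}{Z(0)}\ge\frac{{\cal N}_aN}R
\Big(\alpha\beta-R\delta_R-\frac{C_1}\lambda\Big)-N_m\delta_{R'}-o(N_m).
\end{equation}
First choose $\lambda$ with $C_1/\lambda\le\alpha\beta/4$. Then use
eq.~(\ref{tube}) to choose $R$ with $R\delta_R\le\alpha\beta/4$ and
$\delta_R<\epsilon_\lambda$. Finally choose $R'$ with
$\delta_{R'}\le\theta\alpha\beta/(4R)$. This proves eq.~(\ref{main}), with
$f=\theta\alpha\beta/(8R)$.

Two consequences for the equilibrium state follow, both valid at every
temperature.
\par\noindent
{\bf (i)} For the interface and for the membrane ($n=1,2$), a finite fraction
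of the monomers lies on the surface. Indeed, with $\eta=f/(2\beta)$,
\begin{equation}\label{fraction}
{\rm Prob}\,({\cal C}\le\eta N_m)\le
e^{\beta\eta N_m}\frac{Z(0)}{Z(\beta)}\le e^{-fN_m/2}.
\end{equation}
In the high temperature phase of Ref.~\cite{GKO} this fraction is zero.
\par\noindent
{\bf (ii)} For the membrane ($n=2$) with $c$ bounded away from zero, the
chains change the statistics of the slopes. Let $\ell=\lceil4/\eta\rceil$. Let
$\psi$ be the fraction of sites $\x$ for which some $\x'\ne\x$, at most $\ell$
lattice steps away, has $|z(\x)-z(\x')|\le\ell$. Then
\begin{equation}\label{flat}
\langle\psi\rangle_0=O\big((\ln L)^{-1/2}\big),
\qquad\text{whereas}\qquad
{\rm Prob}\,(\psi\ge\eta c/2)\ge1-e^{-fN_m/2}.
\end{equation}

For the first statement, put ${\bf e}=\x'-\x$ and keep only $|\kk|\le1/\ell$
in eq.~(\ref{gauss}). There $|\hat a(\kk)|^2\ge(\kk\cdot{\bf e})^2/2$. By
square symmetry, the bare variance of $z(\x')-z(\x)$ is at least
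$(4KL^2)^{-1}\sum_{0<|\kk|\le1/\ell}|\kk|^{-2}$, which grows as $\ln L$. This
Gaussian difference thus falls in $[-\ell,\ell]$ with probability
$O((\ln L)^{-1/2})$, and the number of choices of $\x'$ does not depend on
$L$.

For the second statement, note that at most ${\cal N}+N_m/\ell$ contacts are
not followed by another contact within $\ell-1$ steps along their chain. For
large $N$ this number is at most $\eta N_m/2$. Distinct contacts lie over
distinct sites $\x$, because each column has only one contact position and no
site is occupied twice. Two contacts at most $\ell-1$ steps apart have
$|z(\x)-z(\x')|\le\ell$. Hence ${\cal C}>\eta N_m$ implies $\psi\ge\eta c/2$,
and eq.~(\ref{fraction}) applies.

These results differ from those of Ref.~\cite{GKO}, and the mean-field
equation derived there suggests why. It has the form
$-\kappa\phi''-\beta\delta(z)\phi+vc\phi^3=E\phi$, with $c\phi^2$ the monomer
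density. At $E=0$ it has the standard power-law solution \cite{PGG}
$\phi=\sqrt{2\kappa/(vc)}\,/(|z|+2\kappa/\beta)$. This layer holds $2\beta/v$
monomers per unit area at any temperature. When $c$ is larger, the layer is
saturated and only the excess escapes. A single Gaussian trial function cannot
describe a bound and a free population together, so it releases all the
monomers at once. Our bounds allow such a saturation threshold, but they
exclude complete unbinding.

In summary, long self-avoiding chains remain bound to a penetrable surface at
all temperatures, whether the surface is rigid, under tension, or governed by
bending. On a membrane they also keep one component of the slope bounded over
a finite fraction of the area, as an induced tension would. We have not proved
that the mean square height of the covered membrane grows only as $\ln L$,
which is the prediction of Ref.~\cite{GKO} for the bound phase. Because
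eq.~(\ref{tube}) is obtained by contradiction, we also have no explicit lower
bound on $f$ at small $\beta$. Finally, the proof concerns strictly
self-avoiding lattice chains. An extension to soft repulsion would require
the analogue of result (c) for that model.

\end{document}
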